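\documentclass{amsart}
\usepackage{amssymb,enumerate,fullpage}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bp}{{\boldsymbol\phi}}
\newcommand{\bs}{{\boldsymbol\psi}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\db}{\bar\partial}
\newcommand{\WF}{\mathrm{WF}'}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1:} (\emph{#2})}

\begin{document}

\title[Quasilinear Waves on Black Holes]{Local Energy Decay Implies Quasilinear Stability on Radiating Black Hole Spacetimes}
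\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a general class of stationary black holes, we prove that local energy decay for linear scalar waves, with any finite loss of derivatives, is equivalent to small data global existence with integrable local decay for quasilinear null form systems on all radiating spacetimes which settle down to the black hole. The ergoregion may be large, the trapping may be degenerate or superradiant, and energy boundedness is not assumed. The main tool is a coercive modified energy which is monotone up to a local error of low order. The result applies to all subextremal Kerr--Newman black holes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper shows that for scalar waves on a black hole, linear decay is by itself enough to give quasilinear stability. The input is a local energy decay estimate on a stationary background, between compact sets and with an arbitrary finite loss of derivatives. The output is global existence, boundedness of the top order energy, and decay for small solutions of quasilinear systems with the null condition, on every radiating spacetime which settles down to this background.

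Oliver and Sterbenz \cite{OS} derived global existence from local energy decay for semilinear equations, and left quasilinear problems for later work. The obstacle is that an estimate which loses derivatives cannot absorb a perturbation of the metric. One also needs an energy inequality with no loss, and in an ergoregion the conserved energy is not positive. In previous work such an inequality was either assumed or derived from special features of Kerr. Our main observation is that it follows from the red-shift alone.

\subsection{Notation and Metric Assumptions}

Let $\mathcal K\subset\RR^3$ be a bounded open set with smooth boundary, possibly empty, such that $\Sigma=\RR^3\setminus\mathcal K$ is connected. Set $r=|x|$ and $\Sigma_\rho=\Sigma\cap\{r\leq\rho\}$. Functions on $\RR\times\Sigma$ are real and smooth up to the boundary. We write $\partial=(\partial_t,\partial_x)$, $\Omega=(x^i\partial_j-x^j\partial_i)$, and $|f|_{\leq j}=\sum_{|I|\leq j}|\partial^If|$. A Lorentzian metric is \emph{admissible} if the slices $t=const$ are spacelike, and the boundary $\RR\times\partial\Sigma$ is spacelike with future causal vectors pointing outward. No boundary conditions are then needed.

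\begin{defn}[Stationary end states]\label{end_defn}
An admissible metric $g_0$ is a ``stationary end state'' if:
\begin{enumerate}[I)]
\item (Symmetry) Its coefficients do not depend on $t$. We set $\Phi=\Omega_{12}$ if $\mathcal K$ and $g_0$ are invariant under this rotation, and $\Phi=0$ otherwise.
\item (Asymptotic flatness) For large $r$ one has $|\partial^I(g_0-g_M)|\lesssim_I r^{-2-|I|}$, where $g_M=-\Upsilon dt^2+\Upsilon^{-1}dr^2+r^2d\omega^2$, $\Upsilon=1-2M/r$, and $M\in\RR$.
\item\label{red} (Red-shift) Let $p(t)$ be the momentum of a future directed null geodesic which never reaches $\partial\Sigma$. If $p(\partial_t)=p(\Phi)=0$, then $\inf_{t\geq0}|p(t)|=0$.
\end{enumerate}
\end{defn}

\begin{rem}
Condition \ref{red}) is automatic for a black hole with nondegenerate Killing horizons, when the span of $\partial_t$ and $\Phi$ contains a timelike vector at each exterior point (see Appendix \ref{app1}). In that case it places no restriction on the trapped geodesics.
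\end{rem}

We write $\Box_0=\Box_{g_0}$. Fix $R_0>4|M|$ so that $\overline{\mathcal K}\subset\{r<R_0\}$, and so that in $r\geq R_0$ the field $\partial_t$ is timelike and causal curves have $|dx/dt|\leq2$. Let $r_*$ be a smooth radial function equal to $r+2M\log(r-2M)$ for $r\geq R_0$. Following \cite{OS} we use the weights:
\[
u=t-r_*,\qquad \tau_x=\la x\ra,\qquad \tau_-=\la u\ra,\qquad \tau_+=\la(t,x)\ra,\qquad \tau_0=\tau_-/\tau_+ .
\]
Note that $\tau_x^{-1}\lesssim\tau_0\lesssim1$. With $u_\alpha=\partial_\alpha u$, the derivatives tangent to $u=const$ are $\db_\alpha=\partial_\alpha-u_\alpha\partial_t$. An upper index $u$ denotes contraction with $u_\alpha$. We write $f\in\cO(w)$ if $|\partial^I\Omega^Jf|\lesssim_Iw$ for all $I$ and all $|J|\leq2$. Throughout we fix $0<\sigma\leq\frac12$ and set $\eta=\sigma/50$.

\begin{defn}[Radiating metrics]\label{rad_defn}
An admissible metric $g$ on $[0,\infty)\times\Sigma$ is ``radiating with end state $g_0$'' if $k=g^{-1}-g_0^{-1}$ satisfies:
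\begin{equation}\label{rad}
k\in\cO(\tau_+^{-1}\tau_-^{-\sigma}),\qquad k^{uu},\ \db k\in\cO(\tau_+^{-1-\sigma}).
\end{equation}
No smallness or symmetry is required of $k$.
\end{defn}

\subsection{The Local Energy Decay Assumption}

Our only analytic hypothesis is the following.

\begin{assum}[Local energy decay with loss]\label{LED}
For each $\rho$ there is an $\ell$ such that, if $F\in C_0^\infty(\RR\times\Sigma)$ is supported in $r\leq\rho$, the forward solution of $\Box_0\phi=F$ satisfies:
\[
\|\phi\|_{H^1(\RR\times\Sigma_\rho)}\lesssim_\rho\|F\|_{H^\ell(\RR\times\Sigma)} .
\]
\end{assum}

Since $\ell$ is arbitrary, algebraic losses such as those caused by degenerate trapping \cite{BCMP} are allowed.

\subsection{Norms}

For Cauchy data $\bp=(\phi_0,\phi_1)$, a set $O\subseteq\Sigma$, and a function $\phi$, define:
\[
\|\bp\|_{n,O}=\|\tau_x^{-1}\phi_0\|_{L^2(O)}+\|(\partial_x\phi_0,\phi_1)\|_{H^n(O)},\qquad
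E_n(t)=\big\||\partial\phi|_{\leq n}(t)\big\|_{L^2(\Sigma)} .
\]
We omit $O$ when $O=\Sigma$. With $\phi[t]=(\phi,\partial_t\phi)(t)$, Hardy's inequality gives $\|\phi[t]\|_n\lesssim E_n(t)$.

\begin{defn}[Weighted spacetime norms]
Set:
\[
w_1^2=\tau_x^{\eta}\tau_+^{7\eta},\qquad w_2^2=\tau_x^{-1-\eta}\tau_-^{1+6\eta},\qquad
w_*^2=\tau_x^{1+\eta}\big(\tau_+^{7\eta}\min\{\tau_x,\tau_-^{1+\eta}\}+\tau_-^{1+6\eta}\big).
\]
With $\phi_{IJ}=\partial^I\Omega^J\phi$, and with all norms taken on $[0,T]\times\Sigma$, we define:
\begin{align*}
\|\phi\|_{S_s}&=\sum_{|I|\leq s,\,|J|\leq2}\Big(\|\tau_-^{\frac12+3\eta}(\partial,\tau_x^{-1})\phi_{IJ}\|_{L^\infty_tL^2_x}
+\|w_1(\db,\tau_x^{-1})\phi_{IJ}\|_{L^2}+\|w_2(\partial,\tau_x^{-1})\phi_{IJ}\|_{L^2}\Big),\\
\|F\|_{N_s}&=\sum_{|I|\leq s,\,|J|\leq2}\|w_*F_{IJ}\|_{L^2}.
\end{align*}
\end{defn}

\subsection{Main Results I: Linear Estimates}

Write $\Box_0\phi=0$ as $\partial_t\bp=\bL\bp$, where $\bp=\phi[t]$. The Killing energy density is:
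\[
e[\bp]=\tfrac12\sqrt{|g_0|}\,\big(-g_0^{00}\phi_1^2+g_0^{ij}\partial_i\phi_0\partial_j\phi_0\big).
\]
For a quadratic form $\cE$, let $\dot\cE(\bp)=2\cE(\bp,\bL\bp)$ be its derivative along this flow. Our first theorem uses no decay assumption.

\begin{thm}[Modified Energy]\label{energy_thm}
Let $g_0$ be a stationary end state. There are $R,t_*>0$ and a set $\Sigma'$, obtained from $\Sigma$ by removing a collar of $\partial\Sigma$, such that $\{t_*\}\times\Sigma$ lies in the domain of dependence of $\{0\}\times\Sigma'$ for all metrics near $g_0$, and such that the following holds. Let $\chi_\infty(r)$ be a cutoff equal to $0$ for $r\leq2R$ and $1$ for $r\geq3R$. For each $n\geq1$ there is a real symmetric matrix $\bB$ of pseudodifferential operators, with kernel compactly supported in the interior of $\Sigma_{4R}\times\Sigma_{4R}$, such that:
\begin{equation}\label{E_def}
\cE(\bp)=\int\chi_\infty\,e[\bL^n\bp]\,dx+\la\bB\bp,\bp\ra
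\end{equation}
has the following properties for $\bp\in C_0^\infty(\Sigma)$ and some $c,C>0$:
\begin{enumerate}[I)]
\item One has $|\cE(\bp)|+|\dot\cE(\bp)|\leq C\|\bp\|_n^2$, and the coercivity bound:
\begin{equation}\label{coer}
c\|\bp\|^2_{n,\Sigma'}\leq\cE(\bp)+C\|\bp\|^2_{n-1}.
\end{equation}
\item The form is monotone up to a local error whose order is independent of $n$:
\begin{equation}\label{mono}
\dot\cE(\bp)\leq C\|\bp\|^2_{0,\Sigma_{6R}}.
\end{equation}
\item If $\bp$ is supported in $\Sigma_{2R}$, then:
\begin{equation}\label{stat}
\dot\cE(\bp)+c\|\bp\|^2_{n,\Sigma'}\leq C\|(\bp,\bL\bp,\Phi\bp)\|^2_{n-1}.
\end{equation}
\end{enumerate}
\end{thm}

\begin{thm}[Weighted Local Energy Decay]\label{weight_thm}
Let $g_0$ be a stationary end state which satisfies Assumption \ref{LED}. There is an $\ell$ such that for all $s\geq0$, and all $\phi$ vanishing for $t\leq0$ and for large $r$, one has uniformly in $T$:
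\[
\|\phi\|_{S_s}\lesssim_s\|\Box_0\phi\|_{N_{s+\ell}} .
\]
\end{thm}

\subsection{Main Results II: Nonlinear Estimates}

We consider systems for a vector valued $\phi$ of the form:
\begin{equation}\label{eq}
\Box_g\phi+\mathcal G^{\alpha\beta}(t,x,\phi,\partial\phi)\partial_\alpha\partial_\beta\phi=\mathcal N^\alpha(t,x,\phi,\partial\phi)\partial_\alpha\phi .
\end{equation}
Here $\mathcal G^{\alpha\beta}=\mathcal G^{\beta\alpha}$ is scalar and $\mathcal N^\alpha$ is a matrix. We assume that they, and each of their derivatives in $(\phi,\partial\phi)$, lie in $\cO(1)$ uniformly for $|\phi|_{\leq1}\leq1$.

\begin{defn}[Null condition]\label{null_defn}
An array $C^{\alpha_1\ldots\alpha_j}(t,x)$ is ``null of size $w$'' if $C\in\cO(w)$ and $C^{u\ldots u}\in\cO(\tau_0^\sigma w)$. The system \eqref{eq} satisfies the null condition if:
\[
\mathcal G^{\alpha\beta}=A^{\alpha\beta}\phi+B^{\alpha\beta\gamma}\partial_\gamma\phi+O(|\phi|_{\leq1}^2),\qquad
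\mathcal N^\alpha=C^\alpha\phi+N^{\alpha\beta}\partial_\beta\phi+O(|\phi|_{\leq1}^2),
\]
where $A,B,C,N$ are null of size $1$, and $\db A,\db B\in\cO(\tau_0^\sigma)$.
\end{defn}

This includes the classical null condition \cite{Ch,K}, wave maps, and equations $\Box_{g(\phi,x)}\phi=0$ with $g(0,\cdot)=g_0$ and $g(\phi,x)=g_0$ for large $r$. The main result of the paper is:

\begin{thm}[Quasilinear Stability]\label{main_thm}
Let $g_0$ be a stationary end state which satisfies Assumption \ref{LED}, and let $n$ be a sufficiently large even integer. Let $g$ be radiating with end state $g_0$, and let \eqref{eq} satisfy the null condition. There is an $\epsilon_0>0$ such that all data in $C_0^\infty(\Sigma)$ with:
\[
\|\tau_x^4\phi[0]\|_{H^{n+1}\times H^n}=\epsilon\leq\epsilon_0
\]
give rise to a global smooth solution on $[0,\infty)\times\Sigma$. With constants independent of the support of the data, it obeys:
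\begin{gather}
\sup_{t\geq0}E_n(t)+\|\phi\|_{S_{n/2+10}}\lesssim\epsilon,\label{main1}\\
|\phi|_{\leq n/2}\lesssim\epsilon\,(\tau_x\tau_+)^{-\frac12}\tau_-^{-3\eta},\qquad
\int_0^\infty\sup_{\Sigma_\rho}|\phi|_{\leq n/2}\,dt\lesssim_\rho\epsilon .\label{main2}
\end{gather}
\end{thm}

\begin{rem}
For data supported in a fixed ball, the factor $\tau_-^{-\sigma}$ in \eqref{rad} may be dropped where $u<0$, so that $g$ may lose mass. Indeed, for large $C$ the surface $u-r^{-\sigma/2}=-C$ is spacelike. Thus $\phi$ vanishes beyond it, and $k$ may be cut off there by a function of $u$. The constants then depend on the ball.
\end{rem}

The linear hypothesis is also necessary:

\begin{thm}[Equivalence of Linear and Quasilinear Stability]\label{equiv_thm}
For a stationary end state $g_0$ the following are equivalent:
\begin{enumerate}[I)]
\item Assumption \ref{LED} holds.
\item The conclusion of Theorem \ref{main_thm} holds for all radiating metrics with end state $g_0$ and all systems satisfying the null condition.
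\item For each $\rho$ there is an $n$ such that solutions of $\Box_0\phi=0$ with data supported in $\Sigma_\rho$ obey $\int_0^\infty\|\phi[t]\|_{0,\Sigma_\rho}dt\lesssim\|\phi[0]\|_n$.
\end{enumerate}
\end{thm}

\begin{cor}\label{KN_cor}
The conclusion of Theorem \ref{main_thm} holds when $g_0$ is a Kerr--Newman metric with $M>0$ and $a^2+Q^2<M^2$, and $\partial\Sigma$ lies slightly inside the event horizon.
\end{cor}

\subsection{Remarks and references}

Global existence under the null condition on Minkowski space is due to Christodoulou \cite{Ch} and Klainerman \cite{K}. Metcalfe and Sogge \cite{MS} used a local decay estimate with loss as a black box outside obstacles, where the energy is positive. On Schwarzschild and slowly rotating Kerr there are the semilinear results of Luk \cite{L} and the quasilinear results of Lindblad and Tohaneanu \cite{LT}. The semilinear theory of \cite{OS} assumes energy boundedness and two local energy estimates for the time dependent metric itself.

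The closest works are those of Dafermos, Holzegel, Rodnianski and Taylor. In \cite{DHRT1} they treat stationary backgrounds with essentially the geometry of Appendix \ref{app1}, and quasilinear terms of compact spatial support. They assume energy boundedness, a local energy estimate losing one derivative, and an auxiliary physical space identity. They name superradiance as the main obstruction to this identity, and on Kerr they verify it for $|a|\ll M$. In \cite{DHRT2} they reach $|a|<M$, using Carter's separation and the fact that superradiant frequencies are not trapped, and state that they expect an extension to Kerr--Newman. Theorem \ref{main_thm} shows that none of this extra structure is needed for global existence.

For metrics which settle down to Kerr there are the estimates of Ma and Szeftel \cite{MaS} and of Hintz \cite{H1}, which enter the proofs of Kerr stability \cite{H2,Sz}. These rest on the structure of trapping in Kerr. Shlapentokh-Rothman and Tohaneanu \cite{ST}, extending \cite{DR1}, prove linear energy bounds on stationary axisymmetric $C^1$ perturbations of Kerr. They allow stable trapping, but only at nonsuperradiant frequencies.

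Our method is based on a different conservation law. Up to smoothing errors a free wave conserves its \emph{particle number}, an $H^{1/2}$ quantity which is positive whatever the sign of the energy. This is well known from the construction of Hadamard states, and Lemma \ref{half_lem} is a version of the factorization of Junker \cite{J} and G\'erard and Wrochna \cite{GW}. We weight each particle by a positive function of its energy and angular momentum. This degenerates only where both vanish, and there the red-shift provides damping (compare \cite{DR2,V}). For the decay estimates we use standard tools: the multipliers of \cite{DR3,OS}, Alinhac's ghost weight \cite{A}, and interpolation against a high order energy.

The rates \eqref{main2} are not sharp. They are weaker than the peeling estimates of \cite{OS}, where the metric and data may also decay more slowly. We do not treat the weak null condition or the Einstein equations.

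\subsection{Outline of the paper}

Section \ref{energy_sect} contains the main new argument, the proof of Theorem \ref{energy_thm}. In Section \ref{weight_sect} we prove Theorem \ref{weight_thm}, and in Section \ref{nonlin_sect} we prove Theorem \ref{main_thm}. Appendix \ref{app1} verifies the red-shift condition for nondegenerate horizons. Appendix \ref{app2} proves Theorem \ref{equiv_thm} and Corollary \ref{KN_cor}.

\section{Construction of the Modified Energy}\label{energy_sect}

\subsection{The null geodesic flow}

Extend the lapse, shift and induced metric of $g_0$ into $\mathcal K$, averaging over rotations if $\Phi\neq0$. Let $d$ be the signed distance to $\partial\Sigma$, negative in $\mathcal K$, with $d=\infty$ if $\mathcal K=\emptyset$. Fix $d_0>0$ so that $\{d\leq4d_0\}\subset\{r<R_0\}$, and so that $d$ decreases at a uniform rate along future causal curves in $\{|d|\leq4d_0\}$. Set $\Sigma'=\{d\geq3d_0\}$.

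For $z=(x,\xi)$ with $\xi\neq0$, define $H(z)$ by requiring $-Hdt+\xi\,dx$ to be a future directed null momentum. The Hamilton flow $\varphi_t$ of $H$ is the null geodesic flow parametrized by $t$. It preserves $H$ and $\lambda=\xi(\Phi)$, and $\{d\geq d_0\}$ is invariant under the backward flow. We have $H>0$ where $\partial_t$ is timelike. Set:
\[
|z|=|\xi|,\qquad \nu(z)=(H^2+\lambda^2)^{\frac12}/|z| .
\]

\begin{lem}[Uniform red-shift]\label{flow_lem}
There is a $t_*>0$ such that:
\begin{enumerate}[I)]
\item Future causal curves which start in $\{d\leq4d_0\}$ lie in $\{d<-d_0\}$ after time $t_*$.
\item One has $|\varphi_{-t_*}z|\geq16|z|$ for all $z$ in $\mathcal Z=\{d\geq d_0,\ \nu=0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part I) holds for all large $t_*$. The set $\mathcal Z$ lies over $r<R_0$, so it is compact modulo dilations. By condition \ref{red}) of Definition \ref{end_defn}, for each $z\in\mathcal Z$ there is a $t>0$ such that either $\varphi_tz\in\{d<d_0\}$ or $|\varphi_tz|<\frac12|z|$. These conditions are open, so finitely many values of $t$ suffice. Iteration gives $|\varphi_tz|\leq Ce^{-ct}|z|$ whenever $t\geq0$ and $\varphi_tz\in\mathcal Z$. This proves II) for large $t_*$.
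\end{proof}

Part I) gives the domain of dependence property in Theorem \ref{energy_thm}. Set $R=R_0+2t_*+1$. We now change $g_0$ in $r>6R$ so that it extends to $\RR\times X$, where $X=\RR^3\cup\{\infty\}\simeq\mathbb S^3$. To do so, interpolate with a product metric. This keeps the symmetries, keeps the slices spacelike, and keeps $\partial_t$ timelike in $r\geq R_0$. On $X$ we define $|\xi|$ and $dx$ by a $\Phi$-invariant Riemannian metric which is Euclidean in $r\leq6R$. By compactness there is a $\nu_0>0$ such that $\{\nu\leq\nu_0\}$ lies over $r<R_0$, and:
\begin{equation}\label{flow}
z\in\{d\geq d_0,\ \nu\leq\nu_0\}\quad\Longrightarrow\quad|\varphi_{-t_*}z|\geq8|z|,\quad\varphi_{-t_*}z\in\{d>4d_0,\ \nu\leq\nu_0/8\}.
\end{equation}

\subsection{Reduction to a half wave equation}

Let $\Psi^m$ be the classical pseudodifferential operators of order $m$ on $X$, acting on complex functions. We write $\equiv$ for equality modulo smoothing operators, either globally or microlocally on a stated set, and $\|\cdot\|$ for the $L^2(X)$ norm. Besides the basic calculus we use the following standard facts (see \cite{T}).

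\begin{enumerate}[(a)]
\item Real powers of a positive definite elliptic operator of positive order are pseudodifferential.
\item (Egorov) If $P\in\Psi^1$ is symmetric with principal symbol $H$, then $U(t)=e^{-itP}$ is unitary. For $A\in\Psi^m$ with principal symbol $a$, the family $U(-t)AU(t)$ is smooth in $\Psi^m$, with principal symbol $a\circ\varphi_t$ and wave front set $\varphi_{-t}\WF(A)$.
\item If $A\in\Psi^0$ is self-adjoint with principal symbol $a$, and $f$ is smooth, then $f(A)\in\Psi^0$. Its principal symbol is $f(a)$, and each term of its local symbol is a finite sum $\sum_jf^{(j)}(a)q_j$ with $q_j$ independent of $f$.
\item If $K\in\Psi^0$ has principal symbol of modulus less than $c$, then $\|Kw\|^2\leq c^2\|w\|^2+C_N\|w\|^2_{H^{-N}}$ for all $N$.
\end{enumerate}

\begin{lem}[Conservation of particle number]\label{half_lem}
There are a pseudodifferential map $\bp\mapsto v=\mathcal V\bp$ and a symmetric $P\in\Psi^1$ with principal symbol $H$, both commuting with $\Phi$, such that:
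\begin{enumerate}[I)]
\item $\mathcal V$ is a pseudolocal isomorphism from real $H^{j+1}\times H^j$ onto complex $H^{j+\frac12}$, with pseudolocal inverse.
\item $\mathcal V\bL\equiv-iP\mathcal V$.
\item For real $\bp$ one has $\int_Xe[\bp]\,dx=\frac12\la Pv,v\ra$ modulo a smoothing form.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathfrak g=\sqrt{|g_0|}\,g_0^{-1}$ and $\pi=-\mathfrak g^{0\alpha}\partial_\alpha\phi$. Set $a=-1/\mathfrak g^{00}>0$ and $Y=a\mathfrak g^{0j}\partial_j$. Let $\mathcal D=-\partial_i\gamma^{ij}\partial_j$, where $\gamma^{ij}=\mathfrak g^{ij}+a\mathfrak g^{0i}\mathfrak g^{0j}$ is positive definite. The wave equation and the energy become:
\begin{equation}\label{ham}
\dot\phi=a\pi+Y\phi,\qquad\dot\pi=-Y^*\pi-\mathcal D\phi,\qquad\int e\,dx=\tfrac12\int(\pi\dot\phi-\phi\dot\pi)\,dx .
\end{equation}
Moreover $H=a\zeta-Y^j\xi_j$, where $\zeta=(\gamma^{ij}\xi_i\xi_j/a)^{1/2}$.

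We seek $Z\in\Psi^1$ with principal symbol $i\zeta$ which solves:
\begin{equation}\label{riccati}
ZaZ+ZY+Y^*Z+\mathcal D\equiv0 .
\end{equation}
The terms of order two cancel. Adding to $Z$ a lower order operator with symbol $q$ changes the left side by $2ia\zeta q$ to leading order. So \eqref{riccati} can be solved term by term, and $Z$ is unique modulo smoothing operators. The transpose of $Z$ and its conjugates by the flow of $\Phi$ solve the same problem. After averaging we may therefore assume $Z=Z_1+iZ_2$, with $Z_1,Z_2$ real, symmetric, and commuting with $\Phi$. Adding to $Z_2$ a multiple of a finite rank spectral projection, we may also assume $Z_2>0$. Define:
\[
v=Z_2^{-\frac12}(\pi-Z\phi),\qquad\text{so that}\qquad\phi=-Z_2^{-\frac12}\operatorname{Im}v,\quad\pi=Z_2^{\frac12}\operatorname{Re}v+Z_1\phi .
\]
This proves I).

Let $\mathcal B=Y^*+Za$, which has principal symbol $iH$. By \eqref{ham} and \eqref{riccati}, $\partial_t(\pi-Z\phi)\equiv-\mathcal B(\pi-Z\phi)$. The imaginary part of \eqref{riccati} reads $\mathcal BZ_2+Z_2\mathcal B^*\equiv0$. Thus $-iZ_2^{-1/2}\mathcal BZ_2^{1/2}$ is symmetric modulo smoothing operators. Taking $P$ to be its symmetric part gives II). Finally $\int(\pi\dot\phi-\phi\dot\pi)dx=-\operatorname{Im}\int\dot v\bar v\,dx$, which gives III).
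\end{proof}

\subsection{A Lyapunov operator}

Fix $n\geq1$, and an invertible $\Lambda\in\Psi^{n+1/2}$ with principal symbol $|\xi|^{n+1/2}$. Choose $\cR\in\Psi^0$ with principal symbol in $[0,1]$ such that:
\[
\WF(\cR)\subseteq\{d\geq d_0,\ \nu\leq\nu_0\},\qquad\cR\equiv1\ \text{ near }\ \{d\geq2d_0,\ \nu\leq\nu_0/2\}.
\]
Let $0\leq\mu,\mu'\leq1$ be smooth functions on $X$, supported in $\{d\geq2d_0\}$ and equal to $1$ near $\{d\geq3d_0\}$, with $\mu=1$ on the support of $\mu'$.

\begin{prop}\label{lyap_prop}
There is a symmetric $\cA\in\Psi^{2n+1}$ such that $\cA\equiv0$ over $d<d_0$, $\cA\equiv\frac12P^{2n+1}$ over $r>R$, and:
\begin{equation}\label{lyap}
\la\cA v,v\ra\geq c\|\mu'v\|^2_{H^{n+1/2}}-C\|v\|^2,\qquad
\la i[P,\cA]v,v\ra\leq-c\|\cR\Lambda v\|^2+C\|v\|^2 .
\end{equation}
\end{prop}

\begin{proof}
We first find a form which decreases under the map $U=U(t_*)$, and then average it in time. This yields errors of arbitrarily low order, which a G\aa rding inequality for the commutator would not.

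\step{1}{A conserved weight}
Choose $\nu_1>0$ so small that $\mathcal C=\{\nu\leq\nu_1\}$ satisfies $\varphi_{-t}\mathcal C\subset\{\nu\leq\nu_0/2\}$ for $0\leq t\leq t_*$. We claim there is an elliptic $G\in\Psi^{n+1/2}$ with:
\begin{equation}\label{G}
\WF([P,G])\subseteq\mathcal C,\qquad G^*G\equiv P^{2n+1}\ \text{ over }r>R_0 .
\end{equation}
Take $\cR_1\in\Psi^1$, elliptic on $\{\nu=0\}$, with $\WF(\cR_1)\subseteq\mathcal C$. Set:
\[
\Xi=(P^2-\Phi^2+\cR_1^*\cR_1+1)^{\frac14}\in\Psi^{\frac12},\qquad A=\Xi^{-1}P\,\Xi^{-1}\in\Psi^0 .
\]
The operator $\Xi$ is elliptic. Off $\mathcal C$ we have $0\equiv[P,\Xi^4]=\sum_{j=0}^3\Xi^j[P,\Xi]\Xi^{3-j}$. Looking at principal symbols and inducting on the order gives $[P,\Xi]\equiv0$ off $\mathcal C$. Hence $[P,f(A)]\equiv0$ off $\mathcal C$ for polynomials $f$, and by fact (c) for all smooth $f$.

Over $r\geq R_0$ the principal symbol of $A$ is at least some $2c_0>0$. Choose a smooth $f>0$ with $f(y)^2=y^{2n+1}$ for $y\geq c_0$, and set $G=f(A)\Xi^{2n+1}$. Over $r>R_0$, fact (c) gives $G^*G\equiv\Xi^{2n+1}A^{2n+1}\Xi^{2n+1}\equiv P^{2n+1}$. This proves \eqref{G}.

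\step{2}{Damping near $\nu=0$}
We have $\cR\Lambda U=UK\Lambda$, where $K=U^*\cR\Lambda U\Lambda^{-1}\in\Psi^0$. By Egorov's theorem and \eqref{flow}, the principal symbol of $K$ is at most $8^{-n-1/2}$ in modulus, and $K\equiv K\cR$. Applying fact (d) to $w=\cR\Lambda v$ gives:
\begin{equation}\label{damp}
\|\cR\Lambda Uv\|^2\leq\tfrac12\|\cR\Lambda v\|^2+C\|v\|^2 .
\end{equation}

\step{3}{Outflow through the boundary}
By Part I) of Lemma \ref{flow_lem}, $\WF(U^*\mu U)$ lies over $d>4d_0$. Thus $\mu U\equiv\mu U\mu$. Next write $GU=U(G+\Gamma)$, where:
\[
\Gamma=i\int_0^{t_*}U(-t)[P,G]U(t)\,dt\in\Psi^{n+\frac12},\qquad\WF(\Gamma)\subseteq\{\nu\leq\nu_0/2\}.
\]
Since $\mu U$ is a contraction on $L^2$, we obtain:
\[
\|\mu GUv\|^2\leq\|\mu(G+\Gamma)v\|^2+C\|v\|^2=\|\mu Gv\|^2+\la\Gamma'v,v\ra+C\|v\|^2 .
\]
Here $\Gamma'=\Gamma^*\mu^2G+G^*\mu^2\Gamma+\Gamma^*\mu^2\Gamma\in\Psi^{2n+1}$. Its wave front set lies in $\{d\geq2d_0,\ \nu\leq\nu_0/2\}$, where $\cR\equiv1$. Therefore:
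\begin{equation}\label{out}
\|\mu GUv\|^2\leq\|\mu Gv\|^2+C_1\|\cR\Lambda v\|^2+C\|v\|^2 .
\end{equation}

\step{4}{Averaging}
Define:
\[
\mathcal Q=G^*\mu^2G+(2C_1+2)(\cR\Lambda)^*\cR\Lambda,\qquad\cA=\frac1{2t_*}\int_0^{t_*}U(-t)\mathcal QU(t)\,dt .
\]
Then $2t_*\,i[P,\cA]=U^*\mathcal QU-\mathcal Q$, so \eqref{damp} and \eqref{out} give the second bound in \eqref{lyap}. For small $t$ the operators $U(-t)\mu GU(t)$ are uniformly elliptic over the support of $\mu'$. Since $\mathcal Q\geq G^*\mu^2G\geq0$, this gives the first bound.

The set $\{d\geq d_0\}$ contains $\WF(\mathcal Q)$ and is backward invariant, so it contains $\WF(\cA)$. Finally, $\mathcal Q\equiv P^{2n+1}$ over $r>R_0$, and rays which start in $r\geq R$ remain in $r>R_0$ up to time $t_*$. As $P$ commutes with $U(t)$, we get $\cA\equiv\frac12P^{2n+1}$ over $r>R$.
\end{proof}

\subsection{Proof of Theorem \ref{energy_thm}}

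\step{1}{Definition of $\bB$}
For real $\bp$ on $X$ and $v=\mathcal V\bp$, write:
\[
\la\cA v,v\ra-\int_X\chi_\infty e[\bL^n\bp]\,dx=\la\bB_0\bp,\bp\ra ,
\]
with $\bB_0$ a real symmetric pseudodifferential matrix. By Lemma \ref{half_lem}, $\int_Xe[\bL^n\bp]\,dx$ equals $\frac12\la P^{2n+1}v,v\ra$ modulo a smoothing form. Proposition \ref{lyap_prop} therefore shows that $\bB_0\equiv0$ over $\{r>3R\}\cup\{d<d_0\}$. Set $\bB=\chi_0\bB_0\chi_0$, where $\chi_0\in C_0^\infty(\{d>d_0/2,\ r<4R\})$ equals $1$ near $\{d\geq d_0,\ r\leq3R\}$. Then on $X$, modulo smoothing forms, \eqref{E_def} satisfies:
\[
\cE(\bp)=\la\cA v,v\ra,\qquad\dot\cE(\bp)=\la i[P,\cA]v,v\ra .
\]
Both forms are bounded on $H^{n+1}\times H^n$. The operators $\cR,P,\Phi$ are jointly elliptic over $d\geq2d_0$. Together with pseudolocality this gives:
\[
\|\bp\|_{H^{n+1}\times H^n(d\geq3d_0)}\lesssim\|\mu'v\|_{H^{n+1/2}}+\|v\|\lesssim\|\cR\Lambda v\|+\|(v,Pv,\Phi v)\|_{H^{n-1/2}} .
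\]
By \eqref{lyap}, all estimates of the theorem now hold for $\bp$ supported in $\{d>0,\ r<6R\}$, where the metrics on $X$ and $\Sigma$ agree.

\step{2}{Return to $\Sigma$}
Fix $\chi\in C_0^\infty(\{d>0,\ r<6R\})$ with $0\leq\chi\leq1$ and $\chi=1$ on $\{d\geq d_0/4,\ r\leq5R\}$. Let $j^i$ be the flux of the conserved density $e$. Then:
\begin{equation}\label{Edot}
\dot\cE(\bp)=\int\partial_i\chi_\infty\,j^i[\bL^n\bp]\,dx+2\la\bB\bp,\bL\bp\ra=\dot\cE(\chi\bp).
\end{equation}
Applying Step 1 to $\chi\bp$ gives the upper bounds, \eqref{mono}, and \eqref{stat}. For \eqref{coer} we use:
\[
\cE(\bp)=\cE(\chi\bp)+\int_{r\geq5R}(1-\chi^2)e[\bL^n\bp]\,dx+O\big(\|\bp\|_{n,\Sigma'}\|\bp\|_{n-1}\big).
\]
In $r\geq R_0$ the field $\partial_t$ is uniformly timelike, so $e$ is positive and $\bL$ is uniformly elliptic. Since $1-\chi^2\geq(1-\chi)^2$, the integral is at least $c\|(1-\chi)\bp\|^2_{n,\{r\geq5R\}}-C\|\bp\|^2_{n-1}$. Adding the lower bound for $\cE(\chi\bp)$ completes the proof.\qed

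\subsection{Perturbations of the principal part}

We next show that the nonlocal part of $\cE$ tolerates a change of metric with no loss of derivatives. Let $n$ be even, and let $\Delta_n=(1-\Delta)^{n/2}$ on $\RR^3$. For real functions $m^{ij},m^j$ of $(t,x)$, set:
\[
\bL_1\bp=(0,\ m^{ij}\partial_i\partial_j\phi_0+m^j\partial_j\phi_1),\qquad\kappa(t)=\|(m,\partial_tm)(t)\|_{C^{N_0}(\Sigma_{6R})} .
\]

\begin{lem}\label{pert_lem}
There is an absolute constant $N_0$ such that, if $\kappa$ is small, there are real symmetric operators $\bB_1(t)$ with the following property. Given a smooth $\bp(t)$, set $\bs=\Delta_n\chi\bp$ and $\mathbf f=\Delta_n\chi(\partial_t-\bL)\bp-\bL_1\bs$. Then $|\la\bB_1\bs,\bs\ra|\lesssim\kappa\|\bp\|_n^2$, and:
\[
\Big|\frac d{dt}\big(\la\bB\bp,\bp\ra+\la\bB_1\bs,\bs\ra\big)-2\la\bB\bp,\bL\bp\ra\Big|\lesssim\big(\kappa\|\bp\|_n+\|\mathbf f\|_{H^1\times L^2}\big)\|\bp\|_n .
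\]
\end{lem}

\begin{proof}
Let $\bB'=\Delta_n^{-1}\bB\Delta_n^{-1}$. Let $b,l,l_1$ be the principal symbols of $\bB',\bL,\bL_1$, with orders adapted to $H^1\times L^2$. By \eqref{Edot} and the bound for $\dot\cE$, the form $\la\bB\bp,\bL\bp\ra$ is $O(\|\bp\|_n^2)$. Hence $bl$ is skew-Hermitian.

By hyperbolicity $l+l_1$ has distinct imaginary eigenvalues. Let $\Pi_\pm$ be its eigenprojections, and set:
\[
b_1=\Pi_+^*b\,\Pi_++\Pi_-^*b\,\Pi_--b .
\]
Then $(b+b_1)(l+l_1)$ is skew-Hermitian, and therefore so is $bl_1+b_1(l+l_1)$. When $m=0$, the skewness of $bl$ gives $\Pi_+^*b\,\Pi_-=0$, so $b_1=0$. Since $b_1$ is a smooth function of $(x,\xi,m)$, the symbols $b_1$ and $\partial_tb_1$ are $O(\kappa)$ with up to $N_0$ derivatives in $x$.

Let $\bB_1$ be the real symmetric part of the quantization of $b_1$, cut off near $\xi=0$. The first order calculus and the $L^2$ boundedness theorem use only a fixed number of derivatives. They show that the quadratic forms of $\bB_1$, $\partial_t\bB_1$, and $\bB'\bL_1+\bB_1(\bL+\bL_1)$ are $O(\kappa)$ on real $H^1\times L^2$. The lemma now follows from the identities:
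\begin{align*}
\tfrac d{dt}\la\bB\bp,\bp\ra&=2\la\bB\bp,\bL\bp\ra+2\la\bB'\bs,\bL_1\bs+\mathbf f\ra,\\
\partial_t\bs&=(\bL+\bL_1)\bs+\mathbf f+[\Delta_n\chi,\bL]\bp ,
\end{align*}
because the last commutator is $O(\|\bp\|_n)$ in $H^1\times L^2$.
\end{proof}

\section{Proof of the Weighted $L^2$ Estimates}\label{weight_sect}

In this section Assumption \ref{LED} is in force. The loss $\ell$ may increase from line to line, but it never depends on the number of derivatives being estimated.

\subsection{Unweighted estimates}

\begin{lem}[Higher order local estimate]\label{loc_lem}
For each $\rho\geq6R$ there is an $\ell$ such that, for $F,\phi$ as in Assumption \ref{LED}, all $n\geq0$, and all $\rho'<\rho$:
\[
\|\phi\|_{H^{n+1}(\RR\times\Sigma_{\rho'})}\lesssim\|F\|_{H^{n+\ell}} .
\]
\end{lem}

\begin{proof}
The case $n=0$ is the assumption. Suppose the bound holds for $n-1$, and normalize $\|F\|_{H^{n+\ell}}=1$. Since $\partial_t$ and $\Phi$ commute with $\Box_0$, the functions $\phi,\partial_t\phi,\Phi\phi$ are $O(1)$ in $H^n(\RR\times\Sigma_{\rho'})$ for all $\rho'<\rho$. It remains to bound purely spatial derivatives of order $n+1$. In $R\leq r\leq\rho'$ this follows from elliptic regularity.

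Let $\phi'$ be $\phi$ times a radial cutoff which equals $1$ for $r\leq R$ and $0$ for $r\geq2R$, and set $\bp=\phi'[t]$. By the above, $\|\Box_0\phi'\|_{H^n}\lesssim1$, and $\|(\bp,\bL\bp,\Phi\bp)\|_{n-1}$ is $O(1)$ in $L^2_t$. Integrating \eqref{stat} and using \eqref{coer} gives:
\[
\int_{-\infty}^T\|\bp\|^2_{n,\Sigma'}dt\lesssim1+\|\bp(T)\|^2_{n-1}+\Big(\int_{-\infty}^T\|\bp\|^2_n\,dt\Big)^{\frac12}.
\]
The standard energy inequality on domains of dependence of height $t_*$ lets us replace $\Sigma'$ by $\Sigma$ on the left. We absorb the last term, and let $T\to\infty$ along a sequence on which $\|\bp(T)\|_{n-1}\to0$.
\end{proof}

The lemma also holds on $t\leq T$, by causality and a bounded extension of $F$ across $t=T$. From now on $\phi$ is as in Theorem \ref{weight_thm}, and $F=\Box_0\phi$. Define:
\[
\mathsf B_s(p)=\sum_{|I|\leq s}\Big(\|\tau_-^{\frac p2}(\partial,\tau_x^{-1})\partial^I\phi\|_{L^\infty_tL^2_x}+\|\tau_-^{\frac p2}\tau_x^{-\frac{1+\eta}2}(\partial,\tau_x^{-1})\partial^I\phi\|_{L^2}\Big).
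\]

\begin{lem}[Global estimate]\label{glob_lem}
One has $\mathsf B_s(0)\lesssim\|\tau_x^{\frac{1+\eta}2}|F|_{\leq s+\ell}\|_{L^2}$.
\end{lem}

\begin{proof}
We use a result of Metcalfe and Tataru \cite{MT} (see also \cite[\S3]{MST}). It implies this estimate with $s=\ell=0$ for any metric $\tilde g$ on $\RR^{1+3}$ whose difference $\tilde h$ from the Minkowski metric has $\sum_j\sup_{\tau_x\approx2^j}\sum_{|I|\leq2}\tau_x^{|I|}|\partial^I\tilde h|$ sufficiently small. For large $R_1$ there is such a stationary $\tilde g$ with $\tilde g=g_0$ in $r\geq R_1$. Commuting with $\partial_t$ and using elliptic regularity extends the estimate for $\tilde g$ to all $s$.

Let $\chi_1(r)$ equal $0$ for $r\leq R_1$ and $1$ for $r\geq2R_1$. Let $\tilde\phi$ be the forward solution of $\Box_{\tilde g}\tilde\phi=\chi_1F$, which obeys the desired bound. The function $\phi'=\phi-\chi_1\tilde\phi$ solves:
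\[
\Box_0\phi'=(1-\chi_1^2)F-[\Box_0,\chi_1]\tilde\phi .
\]
This source is supported in $r\leq2R_1$. Lemma \ref{loc_lem} and Sobolev embedding in $t$ bound $\phi'$ in $r\leq3R_1$. The estimate for $\tilde g$ then bounds $\chi_1\phi'$.
\end{proof}

\subsection{Weighted estimates}

Let $L=\partial_t+\partial_{r_*}$ and $\underline L=\partial_t-\partial_{r_*}$. With $\chi_1$ as above, set $\psi_I=r\chi_1\partial^I\phi$ and:
\[
\mathsf A_s(q)=\sum_{|I|\leq s}\Big(\|\tau_x^{\frac\eta2}\tau_+^{\frac q2}(\db,\tau_x^{-1})\partial^I\phi\|_{L^2}+\|\tau_+^{\frac q2}(\tau_x/\tau_-)^{\frac{1+\eta}2}r^{-1}L\psi_I\|_{L^2}\Big).
\]
Fix a function $W(u)$ with $1\leq W\leq2$ and $W'=-c\tau_-^{-1-\eta}$, where $c>0$.

\begin{lem}[Gain of weights]\label{gain_lem}
For $0\leq q\leq7\eta$ one has:
\begin{align}
\mathsf A_s(q)&\lesssim\|w_*|F|_{\leq s}\|_{L^2}+\mathsf B_{s+1}(q),\label{AB}\\
\mathsf B_s(1+q-\eta)&\lesssim\|w_*|F|_{\leq s+\ell}\|_{L^2}+\mathsf A_{s+\ell}(q).\label{BA}
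\end{align}
\end{lem}

\begin{proof}[Proof of \eqref{AB}]
Let $\psi=\psi_I$ and $V=\Upsilon r^{-2}$. Comparing $g_0$ with $g_M$ gives $L\underline L\psi-V\Delta_\omega\psi=rF_I$, where:
\[
|F_I|\lesssim|\partial^IF|+\tau_x^{-2}\sum_{|J|\leq|I|+1}|(\partial,\tau_x^{-1})\partial^J\phi| .
\]
Multiply by $2fL\psi$, where $f=r^{1+\eta}\underline u^qW(u)$ and $\underline u=t+r_*$. After integration over $\mathbb S^2$ this yields:
\[
\underline L\big(f|L\psi|^2\big)+L\big(fV|\nabla_\omega\psi|^2\big)-(\underline Lf)|L\psi|^2-L(fV)|\nabla_\omega\psi|^2=2frF_IL\psi .
\]
We may assume $R_1$ is large. On the support of $\psi$ we then have $\underline u\approx\tau_+$, $r\leq2\underline u$, and:
\begin{align*}
-\underline Lf&=r^\eta\underline u^q\big((1+\eta)\Upsilon W+2r|W'|\big)\approx r^\eta\tau_+^q(1+r\tau_-^{-1-\eta}),\\
-L(fV)&=r^{\eta-2}\underline u^qW\big(1-\eta-2qr/\underline u+O(r^{-1})\big)\approx r^{\eta-2}\tau_+^q .
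\end{align*}
Integrate with respect to $dt\,dr_*d\omega$. The boundary terms at $t=T$ are nonnegative. Integrating $L(fV\psi^2)$ in the same way gives the Hardy inequality $\int r^{\eta-2}\tau_+^q\psi^2\lesssim\int r^\eta\tau_+^q|L\psi|^2$. By Cauchy--Schwarz:
\begin{multline*}
\int r^\eta\tau_+^q\big[(1+r\tau_-^{-1-\eta})|L\psi|^2+r^{-2}(|\nabla_\omega\psi|^2+\psi^2)\big]dt\,dr_*d\omega\\
\lesssim\int r^{1+\eta}\tau_+^q\min\{r,\tau_-^{1+\eta}\}|F_I|^2\,dt\,dx .
\end{multline*}
The weight on the right is at most $w_*^2$. For the error terms in $F_I$ we use $\tau_x^{\eta-2}\tau_+^q\lesssim\tau_x^{-1-\eta}\tau_-^q$. This bounds the second term of $\mathsf A_s(q)$, and the first one in $r\geq2R_1$. In $r\leq2R_1$ the first term is directly bounded by $\mathsf B_s(q)$.
\end{proof}

\begin{proof}[Proof of \eqref{BA}]
Let $p=1+q-\eta$ and $w(u)=\tau_-^{p/2}$. Derivatives of $w$ are $O(\tau_-^{p/2-1})$, and in particular bounded. For the Schwarzschild metric one has exactly $[\Box_{g_M},w]\phi=-2w'\Upsilon^{-1}r^{-1}L(r\phi)$. Also $[\partial,r^{-1}Lr]=O(r^{-1})\db+O(r^{-2})(\partial,1)$. Therefore:
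\[
|\partial^I[\Box_0,w]\phi|\lesssim\sum_{|J|\leq|I|+1}\Big(\tau_-^{\frac p2-1}r^{-1}|L\psi_J|+\tau_x^{-1}|(\db,\tau_x^{-1})\partial^J\phi|\Big).
\]
Since $\tau_-^{p-2}\lesssim\tau_+^q\tau_-^{-1-\eta}$, the right side times $\tau_x^{(1+\eta)/2}$ is bounded in $L^2$ by $\mathsf A_{|I|+1}(q)$. Applying Lemma \ref{glob_lem} to $w\phi$ now proves \eqref{BA}, apart from the terms in which derivatives fall on $w$.

These are $O(\tau_-^{p/2-1}|\partial^J\phi|)$ with $|J|\leq s$. In $r\leq2R_1$ they are controlled by $|w\phi|_{\leq s}$. For $r\geq2R_1$, note that $\sup|\psi_J|^2\lesssim\int r^{1+\eta}|L\psi_J|^2dr$ along each integral curve of $L$. Integrating this against $\tau_-^{p-2}du\,d\omega$ gives:
\[
\|\tau_-^{\frac p2-1}r^{-1}\psi_J\|_{L^\infty_tL^2_x}+\|\tau_-^{\frac p2-1}\tau_x^{-\frac{1+\eta}2}r^{-1}\psi_J\|_{L^2}\lesssim\mathsf A_s(q).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{weight_thm}]
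Starting from Lemma \ref{glob_lem}, we use Lemma \ref{gain_lem} to bound in turn $\mathsf A(0)$, $\mathsf B(1-\eta)$, $\mathsf A(7\eta)$, and $\mathsf B(1+6\eta)$, each time with a fixed loss of derivatives. This proves the theorem for the terms with no rotations. Next, $[\Box_0,\Omega]=O(\tau_x^{-2})(\partial^2,\partial)$ with coefficients of symbol type, and $w_*\tau_x^{-2}\lesssim w_2$. We may therefore apply the same estimate to $\Omega\phi$ and then to $\Omega^2\phi$.
\end{proof}

\section{Estimates for Nonlinear Problems}\label{nonlin_sect}

\subsection{Reduction to two a-priori estimates}

Let $s=n/2+10$. For a smooth solution on $[0,T]$ define:
\[
\cX=\sup_{0\leq t\leq T}E_n(t)+\|\phi\|_{S_s} .
\]
Let $T_0$ be a large time, and set $T_1=T_0+t_*+2$. By standard local theory, if $\epsilon$ is small depending on $T_0$, then the solution exists on $[0,T_1]$ and obeys there:
\begin{equation}\label{local}
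\big\|\tau_x^4|\phi|_{\leq n+1}(t)\big\|_{L^2}\leq C(T_0)\epsilon .
\end{equation}

\begin{prop}\label{boot_prop}
Let $n$ be large, let $T\geq T_1$, and assume \eqref{local} and $\cX\leq1$. Then, with implicit constants independent of $T_0$ and $T$:
\begin{align}
\|\phi\|_{S_s}&\lesssim C(T_0)\epsilon+T_0^{-\frac\eta2}\cX,\label{low}\\
\sup_{0\leq t\leq T}E_n(t)&\lesssim C(T_0)\epsilon+T_0^{-\frac\eta4}\cX+\|\phi\|_{S_s}^{\frac1n}\cX^{1-\frac1n}.\label{top}
\end{align}
\end{prop}

\begin{proof}[Proof that Proposition \ref{boot_prop} implies Theorem \ref{main_thm}]
Apply Young's inequality to the last term, and then fix $T_0$ large. This shows that $\cX\leq1$ implies $\cX\leq C\epsilon$. For small $\epsilon$ the metric of \eqref{eq} stays admissible, and a continuity argument gives global existence and \eqref{main1}. The first bound in \eqref{main2} is \eqref{ptws} below. The second follows from the $w_2$ term of the $S_s$ norm, by Sobolev embedding and Cauchy--Schwarz.
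\end{proof}

\subsection{Preliminaries}

Multiplying \eqref{eq} by $\varpi=\sqrt{|g|/|g_0|}$ gives:
\begin{equation}\label{eq2}
\Box_h\phi:=\Box_0\phi+h^{\alpha\beta}\partial_\alpha\partial_\beta\phi=b^\alpha\partial_\alpha\phi,\qquad h=h_0+\varpi\mathcal G,\quad b=b_0+\varpi\mathcal N,
\end{equation}
where $h_0=\varpi g^{-1}-g_0^{-1}$ and $b_0^\beta=-|g_0|^{-1/2}\partial_\alpha(|g_0|^{1/2}h_0^{\alpha\beta})$. Since $g_0^{uu}$ and $\partial g_0$ lie in $\cO(\tau_x^{-2})$, the tensor $h_0$ satisfies \eqref{rad}. We also have:
\begin{equation}\label{div}
u_\beta\partial_\alpha h_0^{\alpha\beta}=\partial_th_0^{uu}+u_\beta\db_\alpha h_0^{\alpha\beta}.
\end{equation}
Thus $h_0$ and $b_0$ are null of size $\tau_+^{-1}\tau_-^{-\sigma}$. The factor $\varpi$ does not affect Definition \ref{null_defn}.

We use null arrays by substituting $\partial_\alpha=u_\alpha\partial_t+\db_\alpha$ for each contracted derivative. Every resulting term then contains either a derivative $\db$ or an extra factor $\tau_0^\sigma$. Since $\partial u_\alpha\in\cO(\tau_x^{-1})$ and $\tau_x^{-1}\lesssim\tau_0^\sigma$, derivatives $\partial^I$ of a null array are null of the same size, and $[\partial,\db]=\cO(\tau_x^{-1})\partial_t$.

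Divide $[0,T_0]$ and $[T_0,T]$ into intervals of length between $1$ and $2$. Divide $\Sigma$ into $\Sigma_{R_0}$ and shells of unit width. We call the products $Q$ of these sets \emph{cells}. All our weights are essentially constant on a cell. Define:
\[
|f|_{j,Q}=\sum_{|I|\leq j,\,|J|\leq2}|Q|^{-\frac12}\|\partial^I\Omega^Jf\|_{L^2(Q)} .
\]
This controls $|f|_{\leq j-3}$ pointwise. On shells it also controls $\sup_{t,r}\|\partial^If\|_{H^2(\mathbb S^2)}$ for $|I|\leq j-2$. Since $H^2(\mathbb S^2)$ is an algebra, for $j\geq10$ these are algebra norms, and their bounded sets are preserved by smooth composition, uniformly in $Q$.

\begin{lem}[Pointwise decay]
With $\theta=(\tau_x\tau_+)^{-\frac12}\tau_-^{-3\eta}$ one has:
\begin{equation}\label{ptws}
|\phi|_{s,Q}\lesssim\theta\,\|\phi\|_{S_s} .
\end{equation}
\end{lem}

\begin{proof}
Normalize $\|\phi\|_{S_s}=1$. On $\Sigma_{R_0}$ the bound is immediate. For $r\geq R_0$ and fixed $t$, let $\psi(r)=r\phi_{IJ}\in L^2(\mathbb S^2)$. Then $\int\tau_-^{1+6\eta}\|\psi'\|^2dr\lesssim1$ and $\|\psi(R_0)\|\lesssim\la t\ra^{-1/2-3\eta}$. Integrate $\psi'$ from $R_0$ if $u\geq0$, and from infinity if $u<0$. By Cauchy--Schwarz, $\|\psi(r)\|\lesssim(\tau_x/\tau_+)^{1/2}\tau_-^{-3\eta}$.
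\end{proof}

Note that $\tau_+^{-1}\tau_-^{-\sigma}\lesssim\theta$. Moreover, $w_*^2\lesssim\tau_x^{1+\eta}\tau_+^{7\eta}\tau_-^{1+\eta}$ gives:
\begin{equation}\label{room}
\frac{w_*\theta}{w_1}\lesssim\tau_0^{\frac12}\tau_-^{-\frac{5\eta}2}\lesssim\tau_+^{-\eta},\qquad
\frac{w_*\theta\tau_0^\sigma}{w_2}\lesssim\tau_0^{\sigma-\frac{11\eta}2}\tau_+^{-\eta}\lesssim\tau_+^{-\eta}.
\end{equation}

\subsection{Proof of the low order estimate}

\begin{proof}[Proof of \eqref{low}]
We use the gain in \eqref{room} to pay for the loss of derivatives. Let $\ell$ be as in Theorem \ref{weight_thm}, and let $f$ be one of $\phi,\partial\phi,\db\phi$. The bound for $E_n$ gives $|f|_{n-2,Q}\lesssim\tau_x^2\cX$. Choose $n$ so large that $\eta(n-s-\ell-4)\geq40(\ell+2)$. This is possible because $\ell$ does not depend on $s$. Sobolev interpolation, which is uniform on cells, then gives:
\begin{equation}\label{interp}
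|f|_{s+\ell+2,Q}\lesssim\tau_+^{\frac\eta4}|f|_{s,Q}+\tau_+^{-10}|f|_{n-2,Q}\lesssim\tau_+^{\frac\eta4}|f|_{s,Q}+\tau_+^{-8}\cX .
\end{equation}
In particular $|\phi|_{s+\ell+2,Q}\lesssim\tau_+^{\eta/4}\theta\lesssim\tau_0^\sigma$, so the cubic terms in \eqref{eq2} also carry a factor $\tau_0^\sigma$. Thus:
\[
|\Box_0\phi|_{s+\ell,Q}\lesssim\tau_+^{\frac\eta4}\theta\,\big(|\db\phi|_{s+\ell+1,Q}+\tau_0^\sigma|\partial\phi|_{s+\ell+1,Q}\big).
\]
By \eqref{room}, \eqref{interp}, and $w_*\lesssim\tau_+^2$, this implies:
\[
w_*|\Box_0\phi|_{s+\ell,Q}\lesssim\tau_+^{-\frac\eta2}\big(w_1|\db\phi|_{s,Q}+w_2|\partial\phi|_{s,Q}\big)+\tau_+^{-6}\cX .
\]
Multiply by $|Q|^{1/2}$ and square sum. The part of $\|\Box_0\phi\|_{N_{s+\ell}}$ in $t\geq T_0$ is then $O(T_0^{-\eta/2}\cX)$. Now apply Theorem \ref{weight_thm} to $\phi$ times a cutoff which equals $0$ for $t\leq0$ and $1$ for $t\geq1$. All contributions from $t\leq T_0$ are at most $C(T_0)\epsilon$ by \eqref{local}.
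\end{proof}

\subsection{Proof of the top order estimate}

\begin{proof}[Proof of \eqref{top}]
We work in $t\geq T_0$, and sum quadratic expressions over the components of $\phi$. Define:
\begin{gather*}
\Theta=\tau_+^{-1}\tau_-^{-\sigma}+|\phi|_{\leq n/2+3},\qquad\Theta'=\tau_0^\sigma\Theta+|\db\phi|_{\leq n/2+3},\qquad\beta(t)=\sup_{\Sigma_{6R}}\Theta,\\
\mathsf R=\Theta\sum_{|I|\leq n}|\db\partial^I\phi|+\Theta'|\partial\phi|_{\leq n} .
\end{gather*}
By \eqref{ptws} we have $\Theta+\Theta'\lesssim\theta\lesssim\min\{\tau_0^\sigma,t^{-1/2}\}$.

\step{1}{Commutation and the energy identity}
Apply $\partial^I$ to \eqref{eq2}, where $|I|\leq n$. In each product at most one factor has more than $n/2+3$ derivatives. The null structure and the bound $\Theta^2\lesssim\Theta'$ give:
\begin{equation}\label{comm}
\big|\Box_h\partial^I\phi-[\Box_0,\partial^I]\phi\big|\lesssim\mathsf R .
\end{equation}
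For $\psi=\partial^I\phi$ and $\mathfrak G=\sqrt{|g_0|}(g_0^{-1}+h)$, define the current:
\[
\mathcal J^\alpha[\psi]=-\mathfrak G^{\alpha\beta}\partial_\beta\psi\,\partial_t\psi+\tfrac12\delta^\alpha_0\,\mathfrak G^{\beta\gamma}\partial_\beta\psi\,\partial_\gamma\psi .
\]
It reduces to $(e,j^i)$ when $h=0$. Its divergence is:
\[
\partial_\alpha\mathcal J^\alpha=-\sqrt{|g_0|}\,\Box_h\psi\,\partial_t\psi-\partial_\alpha\big(\sqrt{|g_0|}h^{\alpha\beta}\big)\partial_\beta\psi\,\partial_t\psi+\tfrac12\sqrt{|g_0|}\,\partial_th^{\alpha\beta}\partial_\alpha\psi\,\partial_\beta\psi .
\]
We have $|h|_{\leq1}\lesssim\Theta$ and $|\partial_th^{uu}|+|\db h|\lesssim\Theta'$. Using the identity \eqref{div} for $h$, we conclude:
\begin{equation}\label{divJ}
|\partial_\alpha\mathcal J^\alpha[\partial^I\phi]|\lesssim\big(\mathsf R+|[\Box_0,\partial^I]\phi|\big)|\partial\phi|_{\leq n} .
\end{equation}

\step{2}{The errors are integrable}
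We claim that:
\begin{equation}\label{integ}
\int_{T_0}^T\big(\|\mathsf R\|_{L^2_x}+\beta\cX\big)dt\lesssim T_0^{-\frac\eta2}\cX .
\end{equation}
It suffices to prove the bound $t_1^{-\eta/2}\cX$ on each interval $\mathcal I\subseteq[t_1,2t_1]\cap[T_0,T]$. We consider three regions.

In $u\leq-t/2$ we have $\theta\lesssim t^{-1-3\eta}$, which is enough.

The region $u\geq t/2$ contains $\Sigma_{6R}$. Here Sobolev embedding on dyadic annuli gives:
\[
\sup_{u\geq t/2}|\phi|_{\leq n/2+4}\lesssim\sum_{I,J}\|\tau_x^{-\frac12}(\partial,\tau_x^{-1})\phi_{IJ}\|_{L^2_x(u\geq t/2)}\lesssim t^{-\frac12-\frac{5\eta}2}\sum_{I,J}\|w_2(\partial,\tau_x^{-1})\phi_{IJ}\|_{L^2_x},
\]
where $|I|\leq s$ and $|J|\leq2$. By Cauchy--Schwarz, $\int_{\mathcal I}\sup_{u\geq t/2}(\Theta+\Theta')\,dt\lesssim t_1^{-\eta}$.

It remains to treat the wave zone $\mathcal W=\{|u|\leq t/2\}$, where $r\approx t$. There $\tau_0^\sigma\Theta\lesssim t^{-1-3\eta}$. Sobolev embedding on unit shells bounds $|\db\phi|_{\leq n/2+3}$ by $t^{-1}\sum_{I,J}\|(\db,\tau_x^{-1})\phi_{IJ}\|_{L^2_x}$. Hence $\int_{\mathcal I}\sup_{\mathcal W}\Theta'dt\lesssim t_1^{-\eta}$.

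For the first term of $\mathsf R$ we use a ghost weight. Let $\zeta\geq0$ equal $1$ on $[-\frac12,\frac12]$ and vanish outside $[-\frac34,\frac34]$. On the support of $\zeta(u/t)$, both $\mathfrak G$ and $du$ agree with their Minkowski values up to $O(t^{-1})$. By \eqref{divJ} we have there, for $|I|\leq n$:
\[
\mathcal J^u[\partial^I\phi]=\tfrac12|\db\partial^I\phi|^2+O(t^{-1})|\partial\phi|_{\leq n}^2,\qquad\partial_\alpha\mathcal J^\alpha[\partial^I\phi]=O(t^{-1})|\partial\phi|_{\leq n}^2 .
\]
Integrating $\partial_\alpha\big(\zeta(u/t)W(u)\mathcal J^\alpha\big)$ over $t\in\mathcal I$ gives $\|\tau_-^{-1}\db\partial^I\phi\|_{L^2(\mathcal W\cap\{t\in\mathcal I\})}\lesssim\cX$. Splitting $\mathcal W$ at $\tau_-=t^{1/4}$, we also have:
\[
\Theta\lesssim t^{-1}\tau_-^{-3\eta}\leq t^{-1-\frac{3\eta}4}+t^{-\frac34}\tau_-^{-1} .
\]
Therefore $\int_{\mathcal I}\|\Theta\db\partial^I\phi\|_{L^2_x(\mathcal W)}dt\lesssim(t_1^{-3\eta/4}+t_1^{-1/4})\cX$. This proves \eqref{integ}.

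\step{3}{The modified energy}
Let $\bp=\phi[t]$. Solving \eqref{eq2} for $\partial_t^2\phi$ gives:
\[
(\partial_t-\bL)\bp=\bL_1\bp+(0,c^\alpha\partial_\alpha\phi),
\]
where $c$ and the coefficients of $\bL_1$ are smooth functions of $(x,h,b)$ which vanish at $h=b=0$. We may assume $n\geq2N_0$. Then Lemma \ref{pert_lem} applies with $\kappa\lesssim\beta$, and the Leibniz rule gives $\|\mathbf f\|_{H^1\times L^2}\lesssim\beta\cX$. Define:
\[
\mathcal F(t)=\int\chi_\infty\mathcal J^0[\partial_t^n\phi]\,dx+\la\bB\bp,\bp\ra+\la\bB_1\bs,\bs\ra .
\]
We have $\partial_t^n\bp-\bL^n\bp=\sum_{j<n}\bL^j\partial_t^{n-1-j}(0,\Box_0\phi/g_0^{00})$, and $|\Box_0\phi|_{\leq n-1}\lesssim\Theta|\partial\phi|_{\leq n}$. Consequently:
\[
\mathcal J^\alpha[\partial_t^n\phi]=(e,j^i)[\bL^n\bp]+O\big(\Theta|\partial\phi|^2_{\leq n}\big).
\]
In particular $|\mathcal F-\cE(\bp)|\lesssim T_0^{-1/2}\cX^2$. Since $[\Box_0,\partial_t^n]=0$, combining \eqref{divJ}, Lemma \ref{pert_lem}, and \eqref{Edot} gives:
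\[
\tfrac d{dt}\mathcal F\leq\dot\cE(\bp)+C\big(\|\mathsf R\|_{L^2_x}+\beta\cX\big)\cX .
\]
By \eqref{mono}, the time integral of $\dot\cE(\bp)$ is at most $C\|\phi\|^2_{S_0}$. This is where the low order of the error in Theorem \ref{energy_thm} is essential. Using \eqref{integ}, \eqref{local}, and \eqref{coer}, we obtain for $T_0\leq t\leq T$:
\[
\|\bp(t)\|^2_{n,\Sigma'}\lesssim C(T_0)\epsilon^2+T_0^{-\frac\eta2}\cX^2+\|\phi\|^2_{S_0}+\|\bp(t)\|^2_{n-1} .
\]
By interpolation the last two terms are $O(\|\phi\|_{S_s}^{2/n}\cX^{2-2/n})$.

Finally, $h$ is small in $C^1$, and $|\Box_h\partial^I\phi|\lesssim|\partial\phi|_{\leq n}$ by \eqref{comm}. The standard energy inequality on a domain of dependence therefore gives $E_n(t)\lesssim\|\bp(t-t_*)\|_{n,\Sigma'}$ for $t\geq T_1$, where time derivatives on the initial slice are eliminated with \eqref{eq2}. For $t\leq T_1$ we use \eqref{local}. This proves \eqref{top}.
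\end{proof}

\appendix

\section{Nondegenerate Horizons}\label{app1}

\begin{prop}\label{hor_prop}
Let $g_0$ be admissible and satisfy I) and II) of Definition \ref{end_defn}. Suppose that each point of $\RR\times\Sigma$ is of one of the following types:
\begin{enumerate}[i)]
\item (Exterior) The span of $\partial_t$ and $\Phi$ contains a timelike vector.
\item (Horizon) The point lies on an invariant Killing horizon with generator $K=\partial_t+\omega_H\Phi$, on which $\nabla_KK=\varkappa K$ for a constant $\varkappa>0$.
\item (Interior) Every future directed null geodesic from the point reaches $\partial\Sigma$.
\end{enumerate}
Then $g_0$ is a stationary end state.
\end{prop}

\begin{proof}
Consider a null geodesic with $p(\partial_t)=p(\Phi)=0$ which never reaches $\partial\Sigma$. Its initial point is not of type iii). It is not of type i) either, since a null vector is never orthogonal to a timelike one. At a point of type ii) its tangent is orthogonal to the null vector $K$, and hence parallel to it. So the geodesic is a generator of the horizon. Its affinely parametrized tangent is a constant multiple of $e^{-\varkappa t}K$, and thus $|p(t)|\to0$.
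\end{proof}

\section{Integrable Decay}\label{app2}

\begin{proof}[Proof of Theorem \ref{equiv_thm}]
The implication I)$\Rightarrow$II) is Theorem \ref{main_thm}. For II)$\Rightarrow$III), take $g=g_0$ and $\mathcal G=\mathcal N=0$ in \eqref{main2}.

Now assume III), and let $F,\phi$ be as in Assumption \ref{LED}. Duhamel's formula reads $\phi[t]=\int_0^\infty e^{t'\bL}(0,F(t-t')/g_0^{00})\,dt'$. Taking the Fourier transform in $t$ gives:
\[
\|\widehat{\phi[\cdot]}(\omega)\|_{0,\Sigma_\rho}\leq\int_0^\infty\big\|e^{t'\bL}(0,\widehat F(\omega)/g_0^{00})\big\|_{0,\Sigma_\rho}dt'\lesssim\|\widehat F(\omega)\|_{H^n} .
\]
Plancherel's theorem yields I) with $\ell=n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{KN_cor}]
Use stationary axisymmetric coordinates with spacelike slices which are regular across the future event horizon $r=r_+$, and which agree with Boyer--Lindquist coordinates for large $r$. Let $\Sigma=\{r\geq r_+-\delta\}$ with $\delta$ small. Then Proposition \ref{hor_prop} applies.

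For the homogeneous wave equation, boundedness of the nondegenerate energy and integrated local energy decay with loss of one derivative are proved in \cite{DRS} for Kerr and in \cite{Ci} for Kerr--Newman. The red-shift estimate \cite{DR2} extends them to $r\geq r_+-\delta$. The $r^p$ argument of \cite{DR3} then gives, for data supported in $\Sigma_\rho$ and some $n$:
\[
\int_t^\infty\|\phi[t']\|^2_{0,\Sigma_\rho}dt'\lesssim\la t\ra^{-\frac32}\|\phi[0]\|^2_n .
\]
By Cauchy--Schwarz on dyadic intervals, condition III) of Theorem \ref{equiv_thm} holds.
\end{proof}

\end{document}
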